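\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\tri}{\mathcal{T}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hyp}{\mathbb{H}^2}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}

\begin{document}

\title{Hyperbolic 3-manifolds outnumber graph manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A census of closed 3-manifolds lists them according to the number of
tetrahedra needed to build them. Hyperbolic manifolds are widely expected
to be typical, yet the orientable censuses computed so far consist
overwhelmingly of graph manifolds.

We prove that the graph manifolds are eventually overtaken. Up to an
exponential factor, $n$ tetrahedra suffice to build exactly $n^{n/12}$
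closed orientable graph manifolds, and at least $n^{n/11}$ closed
orientable hyperbolic manifolds. Moreover, in almost every closed
orientable 3-manifold built from at most $n$ tetrahedra, the hyperbolic
pieces have total volume proportional to $n$. The main tool is an
asymptotically sharp lower bound on the size of a triangulation in terms
of the JSJ decomposition, which we obtain by keeping track of the cells
that crushing the JSJ tori would discard.
\end{abstract}

\maketitle

\section{Introduction}

Much of our experience of 3-manifolds comes from censuses, and it is
natural to ask what a census looks like far beyond the reach of
computation. Take the closed orientable 3-manifolds that can be
triangulated with at most $n$ tetrahedra, each counted once. What is the
geometry of a typical one? Dunfield and W.~Thurston describe this as
arguably the most natural model of a random 3-manifold, and explain why it
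is so hard to analyse \cite{dt-covers}; see also \cite{dt-tunnel}.

Here expectation and evidence disagree. The usual expectation is that
hyperbolic geometry should prevail. However, of the $4978$ irreducible
manifolds of complexity at most ten, only $29$ are hyperbolic, and all the
others are graph manifolds \cite{martelli}. Both families grow
superexponentially, so comparing them requires the constant in the
exponent. For that we need lower bounds on the size of a triangulation
that lose almost nothing.

In this paper we show that:
\begin{enumerate}
\item[(i)] the number of graph manifolds with at most $n$ tetrahedra is
$n^{n/12}e^{O(n)}$ (Corollary~\ref{c-graph});
\item[(ii)] the number of hyperbolic manifolds with at most $n$ tetrahedra
is at least $n^{n/11}e^{-O(n)}$ (Theorem~\ref{t-hyp});
\item[(iii)] for some $\varepsilon>0$, all but a superexponentially small
proportion of the manifolds with at most $n$ tetrahedra have hyperbolic
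pieces of total volume at least $\varepsilon n$ (Corollary~\ref{c-main}).
\end{enumerate}
To our knowledge, it was not previously known that a positive proportion
of these manifolds have a hyperbolic piece at all. We do not prove that
almost all of them are hyperbolic, nor that the exponent $1/11$ is
optimal.

Our starting point is the crushing procedure of Jaco and Rubinstein
\cite{jr}, in the form given by Burton \cite{burton}. Crushing a normal
surface keeps one tetrahedron for each tetrahedron that contains no
quadrilaterals, and flattens everything else. For spheres this loses very
little. For the JSJ tori of a graph manifold it can lose every
tetrahedron, and so the information we need lies in the flattened cells.
Section~\ref{s-cut} sets up a way of recording them.

In Section~\ref{s-piece} we bound the cost of a single Seifert fibred
piece, and in Section~\ref{s-tori} we show that these costs add, even
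though one tetrahedron may pass through many pieces. The key result is
Theorem~\ref{t-jsj}: a triangulation of a non-geometric irreducible
manifold has at least $6\sum|\chi|$ tetrahedra, where the sum runs over
the base orbifolds of the Seifert fibred pieces. In particular, each
independent cycle in the JSJ graph of a graph manifold costs twelve
tetrahedra. In Section~\ref{s-count} we turn this into a count of the
manifolds of small volume. We finish in Section~\ref{s-hyp} by building
hyperbolic manifolds in which each cycle costs only eleven.

Potentially sharp \emph{upper} bounds for the complexity of graph
manifolds are due to Martelli and Petronio \cite{mp} and to Cattabriga and
Mulazzani \cite{cm}. Lower bounds within a constant factor are known for
elliptic and Sol manifolds \cite{lp} and for bounded Seifert fibred spaces
\cite{jackson}. Counts of the form $n^{\Theta(n)}$ are known for manifolds
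with geodesic boundary \cite{fmp}, and Petri and Raimbault describe a
typical random gluing of truncated tetrahedra \cite{pr}. Chapuy and
Perarnau find the exact exponent for coloured triangulations \cite{cp},
where the objects counted are triangulations and not manifolds. The idea
of obtaining many hyperbolic manifolds by varying a graph comes from
\cite{bglm,gl}.

\subsection{Preliminaries}

Manifolds are connected and orientable, and are counted up to
homeomorphism. A \emph{triangulation} is a collection of tetrahedra with
faces identified in pairs, and $t(M)$ is the least number of tetrahedra in
a triangulation of the closed manifold $M$. If $M$ is irreducible and is
not $S^3$, $\R P^3$ or $L_{3,1}$, then $t(M)$ equals Matveev's complexity,
the least number of vertices in a simple spine \cite{matveev}. The letter
$C$ and the notation $O(\cdot)$ involve absolute constants only, and $C$
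may change from line to line.

We write $\vol(M)$ for the total volume of the hyperbolic pieces in the
geometric decompositions of the prime summands of $M$. This is
proportional to the simplicial volume, so $\vol(M)\le Ct(M)$. We call $M$
a \emph{graph manifold} if $\vol(M)=0$.

If $M$ is closed, irreducible and non-geometric, then each JSJ piece is
one of the following: hyperbolic; a \emph{Seifert piece}, meaning a
Seifert fibred space over a hyperbolic orbifold; or a \emph{Klein piece},
meaning the twisted $I$-bundle over the Klein bottle. No two Klein pieces
are adjacent, and no choice of fibrations matches across a JSJ torus. For
a Seifert piece $A$ we write $\chi(A)$ for the orbifold Euler
characteristic of the base.

The \emph{length} of a group presentation is the number of generators plus
the total length of the relators. A triangulation with $n$ tetrahedra
gives a presentation of length $O(n)$. By Hadamard's inequality, a group
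with a presentation of length $s$ has at most $C^s$ torsion elements in
its first homology.

A hyperbolic manifold of volume $v$ has at most $Cv$ cusps, at most $Cv$
primitive closed geodesics shorter than $1$, and at most $Cv$ totally
geodesic thrice-punctured spheres. These are consequences of the Margulis
lemma. For instance, each such sphere has a point in a fixed thick part at
which its group is generated by two short loops. We also use the following
two results.

\begin{theorem}[Jaco and Rubinstein \cite{jr}; see \cite{burton}]
\label{t-crush}
The prime summands of a closed manifold $M$, other than $S^2\times S^1$,
$\R P^3$ and $L_{3,1}$, can be triangulated using at most $t(M)$
tetrahedra in total.
\end{theorem}

\begin{theorem}[Hodgson and Kerckhoff {\cite[Theorem~1.2 and \S5]{hk}}]
\label{t-hk}
Choose a slope on each cusp of a finite volume hyperbolic manifold, and
let $L_i$ be their lengths when each cusp torus is scaled to have area
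one. If $\sum L_i^{-2}<7.5832^{-2}$, then the Dehn filling is hyperbolic,
and the cores of the filling are geodesics shorter than $1$.
\end{theorem}

\section{Cutting along the JSJ tori}\label{s-cut}

Let $M$ be closed, irreducible and non-geometric, and let $\tri$ be a
triangulation of $M$ with $n$ tetrahedra. Isotope the JSJ tori so that
they miss the vertices and meet the edges in as few points as possible.
They are incompressible, so we may also take them to be normal. Remove a
small ball around each vertex, bounded by a vertex linking sphere, and cut
along the tori. Each resulting \emph{piece} $A$ is a JSJ piece with some
balls removed.

Each face of $\tri$ is cut into rectangles and one \emph{hexagon}. Each
tetrahedron is cut into slabs between parallel normal discs, together with
one truncated tetrahedron if it has no quadrilaterals, or two truncated
prisms otherwise. Let $m_A$ be the number of truncated tetrahedra in $A$.

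\begin{defn}
Join the centre of each normal disc to the midpoints of its sides by
\emph{spokes}. For each truncated tetrahedron or prism of $A$, take those
spokes on its boundary that end on a hexagon. Together they form a graph
$G_A\subset\partial A$.

The spokes cut each normal disc into kites, one at each corner. Join each
kite to the next kite along the same edge of the tetrahedron by a parallel
family of \emph{vertical arcs}, in a way that respects the spokes and the
face gluings. The vertical arcs in $A$ then join the points of
$\partial A\setminus G_A$ in pairs.
\end{defn}

This is Matveev's operation of cutting a spine along a normal surface
\cite{matveev}. It presents $A$ as the mapping cylinder of a map from
$\partial A$ to a simple spine $P_A$. The vertical arcs lie over the
2-dimensional regions of $P_A$, and $G_A$ lies over its singular graph
$\Theta_A$. This graph has an edge for each hexagon, a node of degree four
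for each truncated tetrahedron, and a node of degree two for each prism.

\begin{lemma}\label{l-annulus}
Let $c$ be a closed curve in $\partial A\setminus G_A$ that is not
null-homotopic in $M$, and let $c'$ be the curve at the other end of the
vertical arcs from $c$. Then $A$ is not hyperbolic. If $A$ is a Seifert
piece, then $c$ and $c'$ are non-zero multiples of the fibre. If $A$ is a
Klein piece, then $c'$ is homotopic to the image of $c$ under the covering
involution of the boundary torus.
\end{lemma}

\begin{proof}
Both curves lie on tori. It is enough to show that the vertical arcs from
$c$ are not homotopic into the boundary of the JSJ piece. For then $c$
stabilises two distinct boundary planes in the universal cover, and the
three conclusions follow.

Suppose that they are homotopic into the boundary. The region of $P_A$
below $c$ contains a simple closed curve $b$ that is non-trivial in $M$.
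Since $\pi_1(M)$ is torsion-free, we may take $b$ to be two-sided in this
region. The vertical arcs over $b$ form an incompressible annulus $E$ that
is homotopic into the boundary. It is therefore parallel to an annulus
$E'$ in a JSJ torus \cite{waldhausen}.

Some vertical arc over this region is a segment of an edge of $\tri$.
Isotope $b$ to pass below exactly one such segment, and then push it
slightly off. Now $E$ misses the edges of $\tri$, and for one of the two
directions of pushing, $E'$ contains an endpoint of the segment. Replacing
$E'$ with $E$ is an isotopy that reduces the number of intersections with
the edges, a contradiction.
\end{proof}

\section{The cost of a Seifert piece}\label{s-piece}

We begin with a combinatorial inequality. For manifolds it follows from
work of Novik and Swartz \cite{ns}. We need it with arbitrary vertex
links, and so we give a proof using random orderings, in the manner of
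Bagchi and Datta \cite{bd}.

\begin{lemma}\label{l-order}
Let $X$ be a connected complex formed from $m$ tetrahedra by gluing all of
their faces in pairs. Suppose that $X$ has $V$ vertices, and that each
tetrahedron has four distinct vertices. Then $6b_1(X)\le m-2V+6$.
\end{lemma}

\begin{proof}
Order the vertices uniformly at random, and build $X$ by adding them one
at a time. Adding $v$ cones off the subcomplex of its link spanned by the
edges to earlier vertices. If this subcomplex has $c(v)$ components, then
$b_1-b_0$ increases by at most $c(v)-1$. Hence
$b_1(X)-1\le\sum_v(c(v)-1)$.

The link of $v$ is a closed connected surface. If it has $j$ triangles,
then it has at most $j/2+2$ vertices. List these as $u_1,u_2,\ldots$, so
that $u_2$ is adjacent to $u_1$ and each subsequent $u_i$ lies in a
triangle with two of its predecessors. For $u_i$ to be the first listed
vertex of a component, it must lead to a vertex of $X$ earlier than $v$,
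while its adjacent predecessors lead to later ones. This has probability
at most $1/2$ for $i=1$, at most $1/6$ for $i=2$, and at most $1/12$
otherwise. So the expectation of $c(v)-1$ is at most $j/24-1/3$. The links
have $4m$ triangles in total, and the result follows.
\end{proof}

\begin{lemma}\label{l-piece}
Let $A$ be a Seifert piece. On each torus of $\partial A$, take a closed
curve transverse to $G_A$ whose homology class is not a multiple of the
fibre. If these curves cross $G_A$ a total of $\ell$ times, then
$m_A+\ell\ge6|\chi(A)|$.
\end{lemma}

\begin{proof}
Write the interior of the base orbifold as a finite area quotient
$\hyp/\Gamma$. Each boundary plane in the universal cover of $A$
determines a cusp point in $\partial\hyp$. Assign cusp points to the lifts
of the boundary spheres also, in any equivariant way.

Fix a large integer $R$. The group $\Gamma$ is virtually free, so its
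cyclic subgroups are separable. We can therefore choose a torsion-free,
orientation-preserving normal subgroup $\Lambda$ of finite index $\delta$
such that:
\begin{itemize}
\item distinct cusp points at the two ends of a lifted vertical arc are
inequivalent under $\Lambda$;
\item any loop in $\Theta_A$ of length at most $R$ whose image lies in
$\Lambda$ has trivial image.
\end{itemize}
Put $\Sigma=\hyp/\Lambda$. The corresponding $\delta$-fold cover $\hat A$
is a compact core of $\Sigma\times S^1$ with some balls removed. We
\emph{colour} each component of $\partial\hat A$ by its cusp of $\Sigma$.
Within a single hexagon, prism or truncated tetrahedron, two colours agree
precisely when the cusp points of a lift agree.

\emph{Components and links.}
Call an edge of the lifted graph $\hat\Theta$ \emph{proper} if its hexagon
meets three different colours. A truncated tetrahedron with four colours
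meets four proper edges. One with exactly three colours meets two, and we
call it a \emph{turn} in its repeated colour. The others meet none.

Let $D$ be a component of the graph of proper edges, and let $m_D$ be its
number of nodes of degree four. Form a new graph with three copies of each
edge of $D$, one for each of its colours, and join copies of the same
colour wherever their edges meet at a node. The components of this graph
are the \emph{links} of $D$; say there are $V_D$ of them.

Coning off the links gives a space $X_D$. If $m_D>0$ then $X_D$ is
homotopy equivalent to the complex dual to $D$, which has $m_D$ tetrahedra
and $V_D$ vertices and satisfies the hypotheses of Lemma~\ref{l-order}. If
$m_D=0$ then $D$ is a circle, $V_D=3$, and $X_D$ is simply connected. In
either case
\begin{equation}\label{e-order}
6b_1(X_D)\le m_D-2V_D+6.
\end{equation}

The loops in a link fix a cusp point, so their image in $\Lambda$ is
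trivial or cyclic. Call a link \emph{long} if this image is non-trivial,
and \emph{essential} if it has non-trivial image in $\pi_1(\hat A)$. Let
$D$ have $L_D$ long links and $E_D$ essential links. A long link has more
than $R$ edges, and so $\sum L_D\le3\delta e/R$, where $e$ is the number
of edges of $\Theta_A$.

An essential link that is not long contains a loop that is a non-zero
multiple of the fibre. Either this link passes through a turn in its own
colour, or else it runs along the lift of $G_A$ on a single boundary
torus. In the second case it must cross the lift of the chosen curve. Each
turn and each crossing serves only one link, so
\begin{equation}\label{e-links}
\sum_D(m_D+E_D)\le\delta(m_A+\ell)+\sum_DL_D.
\end{equation}

\emph{Covering the base.}
Let $\tilde D$ be a component of the preimage of $D$ in $\hyp\times S^1$,
and let $\Lambda_D$ be its stabiliser. Let $\Omega(\tilde D)$ be the
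convex hull of the limit set of $\Lambda_D$ together with the cusp points
of the essential links of $\tilde D$. We claim that these hulls, over all
$\tilde D$, cover almost all of $\hyp$.

Each lifted proper edge determines an ideal triangle. Orient the edge so
that its three cusp points, in the cyclic order given by the orientation
of $A$, run anticlockwise around $\hyp$. For generic $x\in\hyp$, the edges
whose triangles contain $x$ form a finite cycle $z(x)$.

This cycle winds once around $S^1$. To see this, map each boundary
component to its cusp point, each rectangle to a geodesic, and each
hexagon to a possibly degenerate ideal triangle, and extend equivariantly
over the 3-cells. The preimage of $x$ is homologous to $z(x)$. Our map is
equivariantly homotopic to the Seifert projection, with boundary planes
staying at their cusp points, and so this preimage is also homologous to a
fibre.

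Let $w(x)$ be the winding number of the part of $z(x)$ in $\tilde D$. It
suffices to show that $w=0$ outside $\Omega(\tilde D)$. When $x$ crosses a
geodesic from $\alpha$ to $\beta$, this part of $z(x)$ changes by a union
of circuits, each of which lies both in a link at $\alpha$ and in a link
at $\beta$. So $w$ changes only if two such links are essential, in which
case the geodesic lies in $\Omega(\tilde D)$. Thus $w$ is constant on each
component of the complement of $\Omega(\tilde D)$. Away from the limit set
the cusp points of $\tilde D$ are isolated, so each such component
contains points that lie in no triangle of $\tilde D$. There $w=0$, which
proves the claim.

\emph{Comparing areas.}
Let the free group $\Lambda_D$ have rank $r$. Killing the long links makes
it a quotient of $\pi_1(X_D)$, so $r\le b_1(X_D)+L_D$. If
$\Omega(\tilde D)/\Lambda_D$ has positive area, then by Gauss--Bonnet this
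area is at most $\pi(2r-2+E_D)$. Using \eqref{e-order} and $E_D\le V_D$,
we obtain in all cases
\[
\frac3\pi\area\bigl(\Omega(\tilde D)/\Lambda_D\bigr)\le m_D+E_D+6L_D.
\]
By the claim, these areas sum to at least
$\area(\Sigma)=2\pi\delta|\chi(A)|$. Now \eqref{e-links} gives
$6|\chi(A)|\le m_A+\ell+21e/R$, and we let $R\to\infty$.
\end{proof}

\section{Adding up the pieces}\label{s-tori}

We must now pay for the crossings in Lemma~\ref{l-piece}, using the
tetrahedra that contain quadrilaterals. Each JSJ torus carries one graph
from each side, and these tetrahedra appear as crossings between the two.
The following lemma converts such crossings into a short curve for each
side.

\begin{lemma}\label{l-overlay}
Let $H$ and $K$ be finite graphs in a torus $T$ that meet only at $N$
transverse crossings in the interiors of edges. Let $f,g$ be a basis of
$H_1(T;\Q)$, and let $x,y\ge1$. Suppose that, in general position, every
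closed curve whose class is not a multiple of $f$ crosses $H$ at least $x$
times, and every closed curve whose class is not a multiple of $g$ crosses
$K$ at least $y$ times. Then:
\begin{enumerate}
\item $N\ge x+y-1$;
\item if every closed curve of non-zero class meets both $H$ and $K$, then
$N\ge x+y$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use rational cycles. For a set $S$ of crossings, let $K_S$ be obtained
from $K$ by opening a small gap at each point of $S$, and define $H_S$
likewise. The homology of $T\setminus K_S$ is generated by curves that
pass through each gap at most once. If $|S|<y$ then these curves are all
multiples of $g$, and so by duality $K_S$ carries a cycle of class $g$.
Similarly, $H_S$ carries a cycle of class $f$ if $|S|<x$.

If $N\le x+y-2$, divide the crossings into sets $S$ and $S'$ with $|S|<y$
and $|S'|<x$. Then $K_S$ and $H_{S'}$ are disjoint, which contradicts
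$f\cdot g\ne0$. This proves (1).

For (2), both graphs carry all of $H_1(T;\Q)$. Suppose that $N=x+y-1$, and
divide the crossings so that $|S|=y-1$ and $|S'|=x$. There are two cases.
\begin{itemize}
\item Suppose $K_S$ carries cycles $z$ and $w$ of classes $g$ and $f$
respectively. Since $H$ carries $g$, the cycle $w$ has non-zero
coefficient at some $p\in S'$. Choose $\tau$ so that $z-\tau w$ vanishes
at $p$. Then $z-\tau w$ has zero intersection with the cycle of class $f$
in $H_{S'\setminus\{p\}}$. But $(g-\tau f)\cdot f\ne0$.

\item Otherwise $K_S$ carries only multiples of $g$, and so
$T\setminus K_S$ carries a cycle $c$ of class $g$. Since $K$ carries $f$,
the cycle $c$ has non-zero algebraic crossing with $K$ at some $p\in S$.
Choose any $p'\in S'$ and a cycle $u$ of class $f$ in
$H_{S'\setminus\{p'\}}$. Choose $\tau$ so that $u-\tau c$ has zero
algebraic crossing at $p$. Then $u-\tau c$ has zero intersection with the
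cycle of class $g$ in $K_{(S\setminus\{p\})\cup\{p'\}}$. But
$(f-\tau g)\cdot g\ne0$.\qedhere
\end{itemize}
\end{proof}

\begin{theorem}\label{t-jsj}
Let $M$ be a closed, irreducible, non-geometric manifold. Then
\[
t(M)\ \ge\ 6\sum_A|\chi(A)|,
\]
where the sum runs over the Seifert pieces of $M$.
\end{theorem}

\begin{proof}
We first make two reductions. If there are Klein pieces, pass to the
double cover that unwraps each of them to $T^2\times I$ and is trivial
over the other pieces. Its JSJ decomposition consists of two copies of
each of the other pieces, so it is enough to prove the theorem for this
cover. We may therefore assume that there are no Klein pieces.

Next, take any triangulation of $M$, and position the tori as in
Section~\ref{s-cut}. Suppose each edge meets them at most $W$ times. Pull
everything back along a finite cover of the JSJ graph that has girth
greater than $W+2$. Each piece lifts homeomorphically, so
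Lemmata~\ref{l-annulus} and~\ref{l-piece} still apply, and both the number
of tetrahedra and $\sum|\chi(A)|$ are multiplied by the degree. We work in
this cover, and let $n$ be its number of tetrahedra.

\emph{Bridges.}
We now regard the pieces as glued together, and we \emph{close} the tori
one at a time. When we close $T$, we draw a curve $\gamma_{T,A}$ on $T$
for each of the two adjacent pieces $A$. All curves avoid the centres of
normal discs, and are in general position with respect to the spokes and
to the vertical translates of one another and of themselves.

From a point on a torus, the \emph{ray} into an adjacent piece follows
vertical arcs, passing through any tori that are still open. The ray is
\emph{blocked} if it is about to enter a piece $B$ at a point of $G_B$
(possibly at its very start), or if it travels through $B$ to a closed
torus $T'$ and arrives at a point of $\gamma_{T',B}$. Otherwise it ends,
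unblocked, on a closed torus or a vertex linking sphere.

A \emph{bridge} is a vertical path that passes through no closed torus and
is blocked at both ends. We allow a single point: this is either a point
of $G_A\cap G_B$ on an open torus, or a point of $\gamma_{T,A}\cap G_A$ on
a closed torus. A bridge is \emph{idle} if both of its ends are blocked by
curves on the same torus, and \emph{active} otherwise.

At the start, a ray is blocked only if it begins on a spoke and heads
towards the hexagon of the corresponding face. This happens in both
directions only at the centres of quadrilaterals. So there is exactly one
bridge for each tetrahedron that contains quadrilaterals, and the number
of active bridges is $n-\sum m_A$.

\emph{Closing one torus.}
Let $T$ be an open torus between pieces $A$ and $B$. Choose a basis
$f_A,f_B$ of $H_1(T;\Q)$, using the fibre on any side that is a Seifert
piece. Let $H_A\subset T$ be the set of points whose ray into $A$ is
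blocked without ever returning to $T$. This is a finite graph that
contains $G_A\cap T$. Among closed curves whose class is not a multiple of
$f_A$, let $\gamma_{T,A}$ be one that crosses $H_A$ as few times as
possible, say $x$ times. By Lemma~\ref{l-annulus} we have $x\ge1$. Define
$H_B$, $\gamma_{T,B}$ and $y$ in the same way.

Closing $T$ creates exactly $x+y$ active bridges, and destroys every
bridge that meets $T$. We claim that at least $x+y$ active bridges are
destroyed.

The graphs $H_A$ and $H_B$ cross transversely, and their crossings
correspond to the bridges that meet $T$ exactly once. These bridges are
active. Indeed, an idle bridge runs parallel to part of an edge of the
triangulation, so it gives a closed walk in the JSJ graph shorter than the
girth. Such a walk crosses $T$ an even number of times. By
Lemma~\ref{l-overlay}(1), we therefore have at least $x+y-1$ active
bridges.

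To find one more, enlarge $H_A$ to $H_A^+$ by adding the points whose
vertical arc across $A$ returns directly to $T$ at a point of $G_B$.
Define $H_B^+$ symmetrically. Every closed curve $c$ of non-zero class
meets $H_A^+$. For if $c$ misses $G_A$, then by Lemma~\ref{l-annulus} it
is carried across $A$ to a non-zero multiple $c'$ of the fibre of $A$,
lying on some torus $T'$. If $T'$ is closed then $c'$ meets
$\gamma_{T',A}$. If $T'$ is open then $c'$ meets the graph $G$ of the next
piece, again by Lemma~\ref{l-annulus}, since fibres do not match. The same
argument applies to $H_B^+$.

By Lemma~\ref{l-overlay}(2), the graphs $H_A^+$ and $H_B^+$ cross at least
$x+y$ times. If all of these crossings lie in $H_A\cap H_B$ then we are
done. Otherwise some crossing lies on a bridge that meets $T$ more than
once and has an end blocked by $G_A$ or $G_B$. This bridge is active and
has not yet been counted, which proves the claim.

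\emph{Conclusion.}
The number of active bridges never increases. Once every torus is closed,
each point of $\gamma_{T,A}\cap G_A$ is an active bridge. Hence
\[
n\ \ge\ \sum_A\Bigl(m_A+\sum_{T\subset\partial A}|\gamma_{T,A}\cap G_A|\Bigr),
\]
and we apply Lemma~\ref{l-piece} to each Seifert piece.
\end{proof}

\section{Counting manifolds of small volume}\label{s-count}

Theorem~\ref{t-jsj} limits the number of possible JSJ graphs. In this
section we show that, when the volume is small, all remaining choices
contribute little more than an exponential factor. We begin with closed
geometric manifolds. For a related use of B\'ezout's theorem see
\cite{hp}.

\begin{lemma}\label{l-seifert}
Let $Y$ be a closed Seifert fibred space over a hyperbolic orbifold, with
base of genus $g$, cone orders $\alpha_1,\ldots,\alpha_k$ and Euler number
$e$. If $\pi_1(Y)$ has a presentation of length $s$, then $g+k\le Cs$ and
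$(1+|e|)\prod\alpha_i\le C^s$. In particular, the Seifert invariants of
$Y$ can be written using $O(s)$ bits.
\end{lemma}

\begin{proof}
Passing to a double cover, we may assume that the base is orientable. The
base group has at most $s$ generators, so a surface subgroup of index $d$
has first Betti number at most $ds$. The orbifold Euler characteristic
therefore has absolute value at most $s$, which bounds $g+k$.

After subdividing the relators, the representations
$\pi_1(Y)\to SO(3,\mathbb C)$ form an affine variety defined by equations
of degree at most three in $O(s)$ variables. By B\'ezout's theorem this
variety has at most $C^s$ irreducible components. Irreducible
representations form an open set, and by Schur's lemma they kill the
fibre. So on any component that contains one, the $i$th exceptional fibre
has order dividing $\alpha_i$, and its trace is constant.

The Fuchsian representation is irreducible, and these traces are
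$1+2\cos(2\pi/\alpha_i)$. Let $L$ be the least common multiple of the
$\alpha_i$. Applying field automorphisms of $\mathbb C$, we obtain
irreducible representations with at least $\varphi(L)/2^k$ different lists
of traces. Hence $\varphi(L)\le C^s$, and so $L\le C^s$.

Finally, the torsion subgroup of $H_1(Y)$ has order $|e|\prod\alpha_i$ if
$e\ne0$, and $L^{-2}\prod\alpha_i$ if $e=0$. This order is at most $C^s$,
and $Le$ is an integer, so the result follows.
\end{proof}

The next proof adapts arguments of White \cite{white} and of Agol and Liu
\cite{al}, so as to bound the \emph{sum} of the radii of the Margulis
tubes.

\begin{lemma}\label{l-hyp}
There are at most $C^s(v+2)^{Cv}$ closed hyperbolic manifolds of volume at
most $v$ whose fundamental groups have presentations of length at most
$s$.
\end{lemma}

\begin{proof}
Let $Y$ be such a manifold, and let $r_1,\ldots,r_p$ be the radii of those
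Margulis tubes that have radius at least $2$. Then $p\le Cv$. Removing the
concentric tubes of radii $r_i-1$ leaves a manifold of uniformly bounded
geometry, including its boundary. This has a triangulation with at most
$Cv$ tetrahedra, each uniformly bilipschitz to a standard one, and there
are at most $(v+2)^{Cv}$ such triangulations.

The $i$th meridian is homotopic in the boundary to an edge path of length
at most $Ce^{r_i}$. On a triangulated torus, closed edge paths of length
at most $l$ represent at most $(2l+1)^2$ homology classes, as we see by
intersecting with a basis of two simple dual cycles. So it is enough to
prove that $\sum r_i\le C(s+v)$.

We may assume that the presentation complex $X$ consists of $O(s)$
triangles, and that no generator is trivial. Map $X$ to $Y$ by a
$\pi_1$-isomorphism that sends the vertex to a generic thick point and
straightens each triangle. Let $a_i$ be the area of the preimage of the
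$i$th Margulis tube, so that $\sum a_i\le Cs$. By the coarea formula there
is a concentric tube $U$, of radius between $r_i-1$ and $r_i$, such that
the preimage $\partial X_i$ of $\partial U$ has length at most $a_i$. Let
$X_i$ be the preimage of $U$.

We claim that $H_2(X_i,\partial X_i;\Q)\to H_2(U,\partial U;\Q)$ is
non-zero. Form $Y'$ from $Y\setminus\operatorname{int}U$ by attaching a
$K(\Q^2,1)$ that rationalises $\partial U$. Form $Y''$ from $Y$ by
attaching a $K(\Q,1)$ that rationalises $U$. Both spaces are aspherical,
and there is a natural map $Y'\to Y''$. The only obstruction to lifting
$X\to Y''$ to $Y'$ is the pullback of a generator of
$H^2(U,\partial U;\Q)$. If this vanished, then the inclusion $Y\to Y''$
would factor through $Y'$ up to homotopy. This is impossible, because
$H_3(Y';\Q)=0$ and $H_3(Y;\Q)\cong H_3(Y'';\Q)$.

The edges of $X$ cut $X_i$ into convex discs. Each disc meets the sides of
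its triangle in at most three segments. Say that $k_i$ discs meet all
three sides. A triangle contains at most one such disc over all of the
tubes, and so $\sum k_i\le Cs$.

Relative 2-cycles form the kernel of the incidence matrix between segments
and discs. By the claim, some kernel vector of minimal support has
non-zero image. Within its support, the discs with two segments form the
edges of a graph whose vertices are the segments. By minimality this graph
has at most $3k_i+1$ components, and at most $3k_i+2$ independent cycles.
Expanding along the columns of the discs with three segments, we find that
the relevant minors are at most $3^{k_i}2^{3k_i+2}$. By Cramer's rule we
may take the kernel vector to be integral, with entries at most
$4\cdot24^{k_i}$.

Its boundary represents a non-zero multiple of the meridian of $U$, and so
$2\pi\sinh(r_i-1)\le4\cdot24^{k_i}a_i$. Hence $r_i\le C(1+k_i+a_i)$, and
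we sum over $i$.
\end{proof}

A \emph{marked piece} is a hyperbolic, Seifert or Klein piece, with an
ordering of its boundary tori and a homology basis $\mu,\lambda$ on each.
It has \emph{size at most $s$} if its fundamental group has a presentation
of length at most $s$ in which these pairs of curves are represented by
pairs of words of total length at most $s$.

\begin{lemma}\label{l-marked}
There are at most $C^s(v+2)^{Cv}$ marked pieces of size at most $s$ and
volume at most $v$.
\end{lemma}

\begin{proof}
We take the three types in turn.
\begin{itemize}
\item For a Seifert piece with fibre $f$, choose on each torus a slope
$\nu\in\{7\mu\pm\lambda,\ \mu\pm7\lambda\}$ with
$|\nu\cdot f|\ge7\max(|\mu\cdot f|,|\lambda\cdot f|)$. Filling along these
slopes adds cone points of order at least $7$, so the base remains
hyperbolic and Lemma~\ref{l-seifert} applies. We recover the marked piece
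from the Seifert invariants of the filling, with the cores listed first
and in order, together with the choices of $\nu$, the integers
$\mu\cdot f$ and $\lambda\cdot f$, and some signs. This is $O(s)$ bits in
all.

\item A marked Klein piece is determined, up to boundedly many choices, by
the matrix of the covering involution in the basis $\mu,\lambda$. Applying
Cramer's rule in the homology of the double cover $T^2\times I$ shows that
its entries are at most $C^s$.

\item For a hyperbolic piece with $d\le Cv$ cusps, scale each cusp torus
to have area one. Suppose that $\mu$ is the longer basis curve, so that it
has length at least $1$, and fill along $\nu=10d\mu+\lambda$.
Theorem~\ref{t-hk} applies. By repeated squaring, the filled manifold has
a presentation of length $O(s+d\log d)$, so we may count it using
Lemma~\ref{l-hyp}. There are at most $(Cv)^d$ choices for the ordered list
of cores, and these determine the piece and the slopes $\nu$. Finally,
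$\mu$ meets $\nu$ once and is shorter than $\nu$, which leaves at most six
possibilities on each torus.\qedhere
\end{itemize}
\end{proof}

\begin{theorem}\label{t-count}
For $n\ge2$ and $v\ge0$, there are at most $C^n n^{n/12+Cv}$ closed
manifolds $M$ with $t(M)\le n$ and $\vol(M)\le v$.
\end{theorem}

\begin{proof}
We may assume that $v\le Cn$. Non-zero volumes are bounded below, so we
may round the volumes of summands and pieces up to integers. There are
then only $C^n$ ways of distributing $O(n)$ units of size and volume
amongst them. Since $M$ has $O(n)$ prime summands, each with at most two
orientations, Theorem~\ref{t-crush} reduces us to the case where $M$ is
irreducible.

\emph{Geometric manifolds.}
Lemmata~\ref{l-seifert} and~\ref{l-hyp} deal with Seifert fibred spaces
over hyperbolic orbifolds and with hyperbolic manifolds. For the other
geometries we use the bound $C^n$ on torsion in covers of bounded degree.
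A spherical manifold has a lens space cover of bounded degree, so this
bounds the order of its group. For a Nil manifold it bounds the Euler
number. For a Sol torus bundle it bounds the trace of the monodromy. A Sol
semi-bundle has a gluing matrix with non-zero entries $a,b,c,d$, and its
double cover has trace $\pm2(ad+bc)$, so these entries are bounded also.
In each case the number of manifolds is polynomial in the bound. There are
only finitely many flat manifolds.

\emph{Non-geometric manifolds.}
Cut a minimal triangulation of $M$ as in Section~\ref{s-cut}. At each
corner of each face, take the four normal arcs nearest to the hexagon, or
all of them if there are fewer. Let $Z$ be the union of the spokes that
end on these arcs. Then $Z$ contains every $G_A$, and has $O(n)$ spokes.

Every homotopically non-trivial closed curve in a JSJ torus meets $Z$.
Otherwise, vertical arcs would carry it through four consecutive pieces.
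By Lemma~\ref{l-annulus} none of these is hyperbolic, and no two
consecutive ones are Seifert pieces. So the curve would pass from a
Seifert piece, through a Klein piece, and back. The fibre of the Seifert
piece would then be preserved up to sign by the involution. It would
therefore match a fibration of the Klein piece, which is impossible.

It follows that on each torus, $Z$ contains two simple cycles that form a
homology basis. We use these to mark the pieces on both sides. Let $s_A$
be the number of spokes of $Z$ in $\partial A$. The image of $Z$ cuts the
spine $P_A$ into surfaces of bounded genus, since each is covered by part
of a torus or sphere. So the marked piece $A$ has size $O(s_A)$, and
$\sum s_A=O(n)$.

To specify $M$, choose a spanning tree of the JSJ graph, and list the
marked pieces in depth-first order. Order the tori of each piece so that
the torus leading to its parent comes first and those leading to its
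children appear in order. One bit for each boundary torus now determines
the tree. By Lemma~\ref{l-marked} there are at most $C^n n^{Cv}$
possibilities so far.

It remains to pair off the other $2\beta$ boundary tori, where $\beta$ is
the first Betti number of the JSJ graph. The markings determine the gluing
maps. If the piece $A$ has $d_A$ boundary tori, then $d_A-2\le|\chi(A)|$
for a Seifert piece, $d_A=1$ for a Klein piece, and $d_A\le C\vol(A)$ for
a hyperbolic piece. By Theorem~\ref{t-jsj},
\[
\beta-1=\tfrac12\sum_A(d_A-2)\le n/12+Cv.
\]
The number of pairings is at most $(2\beta)^\beta\le C^n n^{n/12+Cv}$.
\end{proof}

\begin{corollary}\label{c-graph}
For all large $n$, the number of closed graph manifolds with $t(M)\le n$
lies between $C^{-n}n^{n/12}$ and $C^n n^{n/12}$.
\end{corollary}

\begin{proof}
The upper bound is Theorem~\ref{t-count} with $v=0$. For the lower bound
we use the brick $B_4$ of Martelli and Petronio \cite{mp}. This is the
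product of a pair of pants with a circle. Each boundary torus carries a
theta graph, one of whose three slopes is the fibre. They show that $B_4$
has complexity $3$, that gluing two different marked manifolds so as to
match their theta graphs adds nothing to the complexity, and that a gluing
of this kind from a manifold to itself adds at most $6$.

Take a connected cubic graph with $2k$ vertices, and glue copies of $B_4$
accordingly. We use the order three symmetry of the theta graph to ensure
that fibres never match. The result has this JSJ graph, and has complexity
at most $6k+6(k+1)=12k+6$. There are at least $C^{-k}k^k$ such graphs
\cite{bollobas}.
\end{proof}

For these manifolds Theorem~\ref{t-jsj} gives $t(M)\ge12k$, so its
constant cannot be improved.

\section{Hyperbolic manifolds}\label{s-hyp}

Our construction starts from right-angled polyhedra of the kind used for
fully augmented links \cite{purcell}. The work lies in closing up the
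cusps cheaply enough.

\begin{theorem}\label{t-hyp}
For all large $n$, there are at least $C^{-n}n^{n/11}$ closed hyperbolic
manifolds with $t(M)\le n$.
\end{theorem}

\begin{proof}
Let $j$ be large, and draw the 1-skeleton of a $j$-gonal prism on a sphere
in $S^3$. It has a top cycle, a bottom cycle, and $j$ rungs. Let $K$ be
its exterior. Then $\partial K$ consists of a pair of pants for each
vertex and an annulus for each edge. We call the circles between them
\emph{cuffs}. The faces of the prism give discs that cut $K$ into two
balls, the \emph{front} and the \emph{back}.

With the annuli collapsed to ideal vertices, each ball is a polyhedron
whose 1-skeleton is the medial graph of the prism. By Andreev's theorem
\cite{andreev} it can be realised as a right-angled ideal polyhedron. This
makes $K$ hyperbolic, with the annuli as cusps and the pants as totally
geodesic thrice-punctured spheres. Its volume is $O(j)$.

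\emph{The cusped manifolds.}
Label the rungs $R$, the top edges $T$ and the bottom edges $B$. Orient
the two cycles so that, viewed from the front, the anticlockwise order is
$(R,T_{\rm in},T_{\rm out})$ at each top vertex and
$(R,B_{\rm in},B_{\rm out})$ at each bottom vertex.

Given a bijection from top vertices to bottom vertices, glue each top pair
of pants to its partner by the isometry that exchanges front and back and
acts on cuffs by
\[
R\mapsto B_{\rm in},\qquad T_{\rm in}\mapsto B_{\rm out},\qquad
T_{\rm out}\mapsto R.
\]
This reverses orientation and preserves the lengths of horocycles. We
therefore obtain an orientable, complete, finite volume hyperbolic
manifold $N$, containing $j$ glued pairs of pants that we call
\emph{pages}. Each cusp torus of $N$ is a cyclic chain of annuli with
pattern $(RTB)^k$. These integers $k$ sum to $j$.

We choose the bijection so that there are few cusps. Make the gluings one
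at a time. At each stage the chains of annuli form a cubic multigraph on
the unglued pants. Take the next top vertex, and glue it to any bottom
vertex at distance at least three in this multigraph. This creates no loop
and closes no chain, and it excludes at most nine choices. When only nine
pairs remain, we finish arbitrarily. This gives at least $(j-9)!$
bijections, each producing at most $27$ cusps.

\emph{A spine.}
Take the discs for all faces of the prism except the bottom one. These cut
$K$ into a single ball. They cross each $R$ or $T$ annulus in two arcs,
and each $B$ annulus in one. Push every disc slightly towards the front.
Since our gluings exchange front and back, the arcs on the two sides of
each page are now disjoint.

On each cusp torus, the cuffs and the arcs form a trivalent graph.
Consider its dual triangulation. This has a circle of edges within each
annulus. A $B$ circle has one vertex, and an $R$ or $T$ circle has two, a
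front vertex and a back vertex. Between consecutive circles lies a band,
with one triangle for each end of an arc on the corresponding cuff. The
two triangles based on an $R$ or $T$ circle are consecutive in the band,
with the front vertex between them, because all arcs from the other side
of the cuff arrive at the back.

Suppose we extend each such triangulation over a solid torus, without
interior vertices. Take the dual 2-skeleta of these solid tori, together
with the pages and the discs. This is a simple polyhedron in the
corresponding Dehn filling of $N$. Its complement is a ball, and it has
exactly one vertex for each tetrahedron of the solid tori.

\emph{The solid tori.}
Consider a quadrilateral $pqrs$ with one diagonal. A \emph{flip} layers a
tetrahedron onto both triangles and changes the diagonal. A \emph{step} at
a corner not on the diagonal layers a tetrahedron onto the triangle at
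that corner, and moves the corner to the new vertex. Starting with the
diagonal $pr$, perform the moves
\[
q,\quad q,\quad s,\quad\text{flip},\quad r,\quad r,\quad p,\quad\text{flip},
\]
where a letter denotes a step. Then identify the final quadrilateral with
the initial one. This triangulates the product of the quadrilateral with a
circle, using eight tetrahedra.

The circles over $p,q,r,s$ have $1,2,2,1$ vertices. In the bands over
$pq$, $qr$ and $rs$, the triangles occur in the cyclic orders $(q,q,p)$,
$(q,q,r,r)$ and $(s,r,r)$. Take the front vertices of $q$ and $r$ to be
those between their two consecutive steps. Then these are exactly the
three bands of a stretch $B,R,T,B$ of a cusp. The fourth band, over $sp$,
has two triangles.

For a cusp with pattern $(RTB)^k$ and $k\ge3$, use $k$ of these blocks.
Attach them to the sides of a central $k$-gon times a circle. We build
this central part from $k-2$ copies of a triangle times a circle, each
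made of three steps. Any two bands with two triangles are isomorphic, so
the blocks fit together. The result is a solid torus with the required
boundary, using $8k+3(k-2)=11k-6$ tetrahedra. Its meridian $\sigma$ meets
the cuff class $\kappa$ once. If $k\le2$, we instead use any fixed
extension for which $\sigma$ meets $\kappa$ once. There are at most $27$
cusps, so the spine has at most $11j+O(1)$ vertices.

\emph{Hyperbolicity.}
We can replace $\sigma$ with $\sigma+h\kappa$ at a cost of at most $4|h|$
further vertices. To do this, isotope the discs on one side of a cuff so
that their arcs twist $h$ times on the page and twist back on the annulus.
On a cusp torus of area one, there is a real number $\tau$ for which
\[
|\sigma+h\kappa|^2=|\kappa|^{-2}+(h+\tau)^2|\kappa|^2\ge2|h+\tau|.
\]
On each cusp choose $h=\pm1000$, with the same sign as $\tau$. Then
$\sum L_i^{-2}\le27/2000$, and Theorem~\ref{t-hk} applies. The filling $M$
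is hyperbolic, its cores are geodesics shorter than $1$, and
$t(M)\le11j+O(1)$.

\emph{Distinctness.}
We recover $N$ from $M$ by removing at most $27$ geodesics shorter than
$1$, for which there are $O(j^{27})$ choices. By Mostow--Prasad rigidity
this determines the metric on $N$. The position of one labelled face of
the front polyhedron then determines the positions of both polyhedra, and
hence the bijection. Since $N$ has only $O(j)$ totally geodesic
thrice-punctured spheres, there are $O(j)$ such positions. We therefore
obtain at least $(j-9)!/(Cj^{28})$ different manifolds, and we take
$j=n/11-O(1)$.
\end{proof}

\begin{corollary}\label{c-main}
There is an $\varepsilon>0$ such that the following holds for all large
$n$. Among the closed orientable 3-manifolds with $t(M)\le n$, the
proportion with $\vol(M)<\varepsilon n$ is at most $n^{-\varepsilon n}$.
The same is true among the closed orientable irreducible 3-manifolds of
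Matveev complexity at most $n$.
\end{corollary}

\begin{proof}
Both collections contain the manifolds of Theorem~\ref{t-hyp}. By
Theorem~\ref{t-count}, the proportion is therefore at most
$C^n n^{(1/12-1/11+C\varepsilon)n}$. Choose $\varepsilon$ so that
$(C+2)\varepsilon\le1/132$.
\end{proof}

\end{document}
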